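\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb,latexsym}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\TV}{\text{\rm Tot.Var.}}

\begin{document}

\title[Convergence rate of Glimm's method]{On the Convergence Rate of
Glimm's Random Choice Method}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We estimate the $L^1$ error of the Glimm scheme with mesh size $\ve$ for
the $n\times n$ system
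\[
\left\{ \begin{array}{c}
u_t + f(u)_x = 0 \\
u(0,\cdot) = \bar u
\end{array} \right.
\]
with genuinely nonlinear or linearly degenerate fields and data of small
total variation. An explicit randomized sampling sequence gives an
expected error $O(\ve^{4/7})$, beyond the known rate
$\sqrt\ve\,|\ln\ve|$. For Glimm's original independent sampling we obtain
the optimal rate $\sqrt\ve$. Uniformly in the data, no deterministic
sequence does better than $\ve^{1/2}$ and no random one does better than
$\ve^{3/4}$.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

On functions of small total variation, a strictly hyperbolic system
\begin{equation}\label{E:sys}
u_t + \left[ f(u) \right]_x = 0
\end{equation}
with genuinely nonlinear or linearly degenerate fields has a
{\it Standard Riemann Semigroup} (SRS) $S$, see~\cite{BLY,Br2}. The
trajectories of $S$ are the limits of Glimm's approximations
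\cite{G,Br1}, which depend on a mesh size $\ve$ and on a sequence of
sampling points. Our purpose is to find how the $L^1$ error depends on this
sequence, and in particular whether the exponent $1/2$ can be exceeded.

For deterministic sequences of low discrepancy, Bressan and
Marson~\cite{BM} proved that the error is $o(\sqrt\ve\,|\ln\ve|)$. The same
rate was later obtained without genuine nonlinearity, see
\cite{AM,HJY,MB} and the survey~\cite{Br3}. For the independent random
samples of~\cite{G}, whose discrepancy over $m$ steps has order
$m^{-1/2}$, the method of~\cite{BM} only leads to the exponent $1/3$. In
the scalar case, Hoff and Smoller~\cite{HS} and Lucier~\cite{Lu} gave error
bounds; the latter proved that independent samples have expected error
$O(\sqrt\ve)$. Stratified and equidistributed sequences have long been
preferred in computations~\cite{Ch,Co}. However, we know of no sequence for
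which an exponent larger than $1/2$ was proved for general BV data, even
for a single equation.

Here we construct such a sequence, for $n\times n$ systems, with exponent
$4/7$. We also show that an improvement of this kind, uniform in the data,
cannot be had without randomization. Along the way, Lucier's bound is
extended to systems, which determines the rate of Glimm's original scheme.

The method comes from Bianchini and Colombo~\cite{BC}. They compare two
evolutions using the Lipschitz continuity of only one of them, and measure
the local discrepancy on Riemann problems. We let the Lipschitz evolution
be a {\it random} one, which solves \eqref{E:sys} exactly for $m$ time
steps and then samples once. Its own error is small because it samples
rarely and without bias. The sampling points are then arranged so that, on
every Riemann problem, $m$ steps of Glimm's scheme coincide with one step
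of this evolution. What remains to be estimated is due to wave interactions
alone.

The results are stated in Section~\ref{S:main}, and the main theorem is
proved in Section~\ref{S:proof}. Section~\ref{S:iid} deals with independent
sampling and Section~\ref{S:lower} with the lower bounds.

\section{Notation and Main Results}\label{S:main}

Let $f$ be smooth near the origin of $\R^n$. We assume that $Df$ has
eigenvalues $\lambda_1<\dots<\lambda_n$ and that each field is genuinely
nonlinear or linearly degenerate. After a linear change of $(t,x)$ and a
restriction of the neighborhood, the wave speeds of the $n$ families lie in
disjoint compact subintervals of $\left]0,1\right[$. Functions of bounded
variation are taken right continuous, $\|\cdot\|$ is the norm of
$L^1(\R)$, and $C$ denotes constants that depend only on $f$.

The right eigenvectors $r_k$ are normalized by $D\lambda_k\,r_k=1$ for
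genuinely nonlinear fields and by $|r_k|=1$ otherwise. A $k$--wave of
strength $\sigma$ is a shock if the field is genuinely nonlinear and
$\sigma<0$. In the other cases it follows the flow of $r_k$ for time
$\sigma$. Two waves {\it approach} if the left one has the higher family,
or if they have the same genuinely nonlinear family and one of them is a
shock. For $u$ piecewise constant with compact support, solve the Riemann
problems at its jumps and set
\[
V(u)=\sum|\sigma| \ , \qquad
Q(u)=\sum_{\text{approaching}}|\sigma\sigma'| \ .
\]
Let $\D_0$ be the set of such $u$ with $V(u)+C_0Q(u)<\delta$, and let $\D$
be its $L^1$ closure. For a suitable $C_0$ and small $\delta$, the SRS has
the following properties~\cite{BLY,Br2}:
\begin{itemize}
\item[(i)] $S$ is a semigroup on $\D$, whose trajectories are the limits of
front tracking approximations;
\item[(ii)] $\|S_tu-S_sv\|\le L\,(|t-s|+\|u-v\|)$ for a constant $L$;
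\item[(iii)] on piecewise constant data, $S_t$ is obtained by solving the
Riemann problems, as long as their waves do not meet.
\end{itemize}

Fix $\ve>0$. The {\it cells} are $I_i=\left[i\ve,(i+1)\ve\right[$, and the
{\it node} $i$ is the point $i\ve$. For $\theta\in\left[0,1\right[$ define
\[
(P_\theta u)(x)=u\bigl((i+\theta)\ve\bigr)\qquad\text{for } x\in I_i \ .
\]
Glimm's approximations with sampling sequence $(\theta_j)_{j\ge1}$ are
\begin{equation}\label{E:glimm}
u^0=P_0\bar u \ , \qquad u^j=P_{\theta_j}S_\ve u^{j-1} \ .
\end{equation}
By (iii), only Riemann problems are solved in \eqref{E:glimm}.

A {\it sweep} of length $m$ and phase $\Theta\in\left[0,1\right[$ is the
string of sampling points
\begin{equation}\label{E:sweep}
\frac{\Theta}{m} \ ,\ \frac{1+\Theta}{m} \ ,\ \dots\ ,\
\frac{m-1+\Theta}{m} \ .
\end{equation}
The {\it sweeping sequence} begins with one sweep of length $1$. Then, for
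$\ell=0,1,\dots$, the indices $2^{7\ell}<j\le2^{7(\ell+1)}$ are filled with
sweeps of length $2^\ell$. All phases are independent and uniformly
distributed. This sequence does not depend on $f$, $\bar u$ or $\ve$. Our
main result is the following.

\begin{theorem}\label{T:main}
There are $\delta_0,C>0$ with this property. Let $\bar u\in L^1(\R,\R^n)$
with $\TV(\bar u)\le\delta_0$, let $\ve>0$, and let $t=N\ve$ with $N$ a
positive integer. Then the approximations \eqref{E:glimm} with the sweeping
sequence satisfy
\begin{equation}\label{E:main}
\E\,\bigl\|u^N-S_t\bar u\bigr\|\le C\cdot t^{3/7}\cdot\ve^{4/7} \ .
\end{equation}
\end{theorem}

The estimates of~\cite{BM} concern one datum and one sequence. In that
form, Theorem~\ref{T:main} gives

\begin{corollary}\label{C:as}
Fix $\bar u$ as above and $t>0$. For almost every realization of the
sweeping sequence, as $\ve\to0$ through the negative powers of $2$,
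\[
\bigl\|u^{\lfloor t/\ve\rfloor}-S_t\bar u\bigr\|
=O\bigl(\ve^{4/7}\,|\ln\ve|^2\bigr) \ .
\]
\end{corollary}

The proofs rest on two estimates. The first is the error formula on
which~\cite{BC} is based, see \cite[Theorem~2.9]{Br2}.

\begin{lemma}\label{L:err}
If $w\colon[0,\tau]\to\D$ is Lipschitz continuous in $L^1$, then
\[
\bigl\|w(\tau)-S_\tau w(0)\bigr\|\le L\int_0^\tau\liminf_{h\to0^+}
\frac{\|w(t+h)-S_hw(t)\|}{h}\,dt \ .
\]
\end{lemma}

The second provides a random evolution that can take the place of $S$ in
such a formula. A {\it random sampling} $P$ replaces $u$, on each cell, by
its value at a uniformly distributed point of that cell. The joint law of
these points is arbitrary; $P_\Theta$ with $\Theta$ uniform is an example.
Every random sampling satisfies
\begin{equation}\label{E:iso}
\E\,\|Pu-Pv\|=\|u-v\| \ .
\end{equation}

\begin{proposition}\label{P:ideal}
Let $\tau>0$, let $P^{(1)},P^{(2)},\dots$ be independent random samplings,
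and set $T_p=P^{(p)}S_\tau$. Then $T_pu\in\D$ almost surely for every
$u\in\D$. Moreover, for $u,v\in\D$ and $K\ge1$,
\begin{align}
\E\,\bigl\|T_K\cdots T_1u-T_K\cdots T_1v\bigr\|&\le C\,\|u-v\| \ ,
\label{E:lip}\\
\E\,\bigl\|T_K\cdots T_1u-S_{K\tau}u\bigr\|&\le C\,\ve\sqrt K \ .
\label{E:kuz}
\end{align}
\end{proposition}

\noindent Theorem~\ref{T:main} is obtained in three steps.
\begin{itemize}
\item[(1)] Prove Proposition~\ref{P:ideal}.
\item[(2)] Bound the distance between one sweep and $P_\Theta S_{m\ve}$ in
terms of the pairs of nearby waves that have different speeds.
\item[(3)] Bound the total amount of such pairs over all sweeps, and add up
the local errors by means of \eqref{E:lip}.
\end{itemize}

\noindent Step~(1) already settles the case of independent samples. As
in~\cite{G}, the sampling point may now vary from cell to cell.

\begin{theorem}\label{T:iid}
Replace $P_{\theta_1},P_{\theta_2},\dots$ in \eqref{E:glimm} by independent
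random samplings. For $\bar u$, $\ve$ and $t=N\ve$ as in
Theorem~\ref{T:main},
\[
\E\,\bigl\|u^N-S_t\bar u\bigr\|\le C\sqrt{\ve\,t} \ .
\]
For every system \eqref{E:sys} having an admissible jump, the exponent
$1/2$ is optimal.
\end{theorem}

The last theorem limits what any choice of the sequence can achieve.

\begin{theorem}\label{T:lower}
There is a $2\times2$ system, satisfying our assumptions, with this
property. For every $\delta_1>0$ there is $c>0$ such that, whenever
$\ve=q^{-2}$ and $N=q^2$ with $q\ge32$ an integer:
\begin{itemize}
\item[(a)] for every sequence $(\theta_j)$ there is a compactly supported
$\bar u$ with $\TV(\bar u)\le\delta_1$ and
$\|u^N-S_1\bar u\|\ge c\,\ve^{1/2}$;
\item[(b)] for every random sequence $(\theta_j)$ there is a
deterministic $\bar u$ of the same kind with
$\E\,\|u^N-S_1\bar u\|\ge c\,\ve^{3/4}$.
\end{itemize}
\end{theorem}

\section{Proof of the main results}\label{S:proof}

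We may assume that $\bar u$ has compact support. Indeed, setting $\bar u=0$
outside a large interval does not increase its variation, and does not
change $u^N$ or $S_t\bar u$ on a given bounded set.

We shall use Glimm's interaction estimate~\cite{G,Br2}. Let two adjacent
Riemann problems have strengths $\sigma'_k$ and $\sigma''_k$, and let
$\sigma_k$ be the strengths for the problem joining the two outer states.
Then
\begin{equation}\label{E:inter}
\sum_k|\sigma_k-\sigma'_k-\sigma''_k|\le C D \ , \qquad
D=\sum_{\text{approaching}}|\sigma'_h\sigma''_k| \ .
\end{equation}
If $\delta$ is small, suppressing the middle state in a function of $\D_0$
decreases $Q$ by at least $D/2$ and does not increase $V+C_0Q$.

We begin with step~(1), and recall the stability functional
of~\cite{BLY,LY}. For $u\in\D_0$, let $A_k^\pm[u](x)$ be the total strength
of the following waves of $u$: those of families $>k$ on the left of $x$,
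those of families $<k$ on the right of $x$, and, if the $k$--th field is
genuinely nonlinear, the $k$--waves on the right of $x$ (for the sign $+$)
or on its left (for the sign $-$). Put
\[
w_k^\pm[u]=\kappa_1A_k^\pm[u]+\kappa_2Q(u) \ , \qquad
\mathbf u=\bigl(u,w_1^\pm[u],\dots,w_n^\pm[u]\bigr) \ .
\]
Let $q_1,\dots,q_n$ be the parameters along the $n$ successive Hugoniot
curves that join $u(x)$ to $v(x)$, with positive and negative parts
$q_k^\pm$. Define
\begin{align*}
\mathcal L(\mathbf u,\mathbf v)&=\sum_k\Bigl[
q_k^+\bigl(1+w_k^+[u]+w_k^-[v]\bigr)+
q_k^-\bigl(1+w_k^-[u]+w_k^+[v]\bigr)\Bigr] \ ,\\
\Phi(u,v)&=\int\mathcal L\bigl(\mathbf u(x),\mathbf v(x)\bigr)\,dx \ .
\end{align*}
Take $\kappa_1$ large, then $\kappa_2$ large, then $\delta$ small. By
\cite{BLY} or \cite[Theorem~8.2]{Br2}, $\Phi(u,v)$ is equivalent to
$\|u-v\|$, and along two $\nu$--approximate front tracking solutions it
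increases by at most $C\nu$ per unit time. In that statement nonphysical
fronts are not resolved into waves. Their total strength is at most $\nu$,
so resolving them changes the weights only by $O(\nu)$.

As in Kuznetsov's method~\cite{K}, we average over translations. Fix a
smooth probability density $\chi$ supported in $[-1,1]$, let
$\chi_\rho(y)=\rho^{-1}\chi(y/\rho)$, and set
\[
\Phi_\rho(u,v)=\int\Phi\bigl(u,v(\cdot-y)\bigr)\,\chi_\rho(y)\,dy
\quad\text{for }\rho>0 \ , \qquad \Phi_0=\Phi \ .
\]
Following~\cite{CG}, we pass to the lower semicontinuous envelope on
$\D\times\D$: $\Psi_\rho(u,v)$ is the infimum of
$\liminf\Phi_\rho(u_\nu,v_\nu)$ over sequences in $\D_0$ with $u_\nu\to u$
and $v_\nu\to v$. Since $\|v-v(\cdot-y)\|\le C|y|$,
\begin{equation}\label{E:equiv}
\|u-v\|\le C\bigl(\Psi_\rho(u,v)+\rho\bigr) \ , \qquad
\Psi_\rho(u,v)\le C\bigl(\|u-v\|+\rho\bigr) \ .
\end{equation}

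\begin{lemma}\label{L:psi}
Let $u,v\in\D$ and let $P$ be a random sampling. Then $Pu\in\D$ almost
surely, and
\begin{align}
\Psi_\rho(S_tu,S_tv)&\le\Psi_\rho(u,v) && (\rho\ge0) \ ,\label{E:p1}\\
\E\,\Psi_0(Pu,Pv)&\le\Psi_0(u,v) \ ,\label{E:p2}\\
\E\,\Psi_\rho(Pu,v)&\le\Psi_\rho(u,v)+C\ve^2/\rho && (\rho>0) \ .
\label{E:p3}
\end{align}
\end{lemma}

\begin{proof}
Let first $u,v\in\D_0$. Translates of front tracking solutions are front
tracking solutions. Hence the quoted theorem gives
$\Psi_\rho(S_tu,S_tv)\le\Phi_\rho(u,v)$ in the limit $\nu\to0$. By (ii) and
lower semicontinuity, \eqref{E:p1} follows on all of $\D$.

The sequence of values of $Pu$ is obtained from that of $u$ by suppressing
states one at a time. Thus $Pu\in\D_0$. At each suppression, the value of
$A_k^\pm$ at a remaining state grows by at most $CD$, while $Q$ drops by
$D/2$. Since $\kappa_2\gg\kappa_1$, if $\xi_i$ is the sampling point in
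$I_i$ we get
\begin{equation}\label{E:weights}
w_k^\pm[Pu](x)\le w_k^\pm[u](\xi_i)\qquad\text{for a.e. }x\in I_i \ .
\end{equation}
The function $\mathcal L$ is nondecreasing in the weights. Therefore
$\Phi(Pu,Pv)\le\ve\sum_i\mathcal L(\mathbf u(\xi_i),\mathbf v(\xi_i))$, and
$\E\,\Phi(Pu,Pv)\le\Phi(u,v)$.

Next, write $\Phi_\rho(u,v)=\int\Lambda(\mathbf u(x),x)\,dx$, where
\[
\Lambda(\mathbf a,x)=\int\mathcal L\bigl(\mathbf a,\mathbf v(x-y)\bigr)\,
\chi_\rho(y)\,dy \ .
\]
As $\mathcal L$ is Lipschitz continuous, the function
$\Lambda(\mathbf a,\cdot)-\Lambda(\mathbf b,\cdot)$ is the convolution of
$\chi_\rho$ with a function bounded by $C|\mathbf a-\mathbf b|$. Its
Lipschitz constant is thus at most $C|\mathbf a-\mathbf b|/\rho$. Use
\eqref{E:weights}, and then symmetrize in $x$ and $x'$:
\begin{align*}
\E\,\Phi_\rho(Pu,v)-\Phi_\rho(u,v)
&\le\sum_i\frac1\ve\iint_{I_i\times I_i}
\bigl[\Lambda(\mathbf u(x'),x)-\Lambda(\mathbf u(x),x)\bigr]\,dx\,dx'\\
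&\le\sum_i\frac{C}{\ve\rho}\iint_{I_i\times I_i}
|\mathbf u(x')-\mathbf u(x)|\,|x-x'|\,dx\,dx'\\
&\le C\,\frac{\ve^2}{\rho}\,\TV(\mathbf u)\le C\,\frac{\ve^2}{\rho} \ .
\end{align*}

For general $u,v\in\D$, take sequences $u_\nu,v_\nu$ along which
$\Phi_\rho$ tends to $\Psi_\rho(u,v)$. By \eqref{E:iso}, a subsequence
satisfies $Pu_\nu\to Pu$ and $Pv_\nu\to Pv$ almost surely. Hence
$Pu\in\D$, and Fatou's lemma gives \eqref{E:p2} and \eqref{E:p3}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:ideal}]
Iterate \eqref{E:p1} and \eqref{E:p2}, conditioning each time on the
previous samplings. With \eqref{E:equiv}, this gives \eqref{E:lip}. In the
same way, \eqref{E:p1} and \eqref{E:p3} give
\[
\E\,\Psi_\rho\bigl(T_K\cdots T_1u,S_{K\tau}u\bigr)
\le\Psi_\rho(u,u)+CK\ve^2/\rho\le C\rho+CK\ve^2/\rho \ .
\]
The choice $\rho=\ve\sqrt K$ yields \eqref{E:kuz}.
\end{proof}

For the other two steps we need Liu's wave tracing~\cite{L}. We use a
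Lagrangian version, similar to that of~\cite{BiM}, and give the details.
Consider a run $u^0,u^1,\dots$ of the scheme with any sampling sequence,
where $V_0=V(u^0)$ is small.

A wave of strength $\sigma$ in $u^j$ is regarded as an interval of
{\it particles} of measure $|\sigma|$, ordered from left to right. A
particle $\alpha$ inherits the family and the sign of its wave. It has a
node $x_\alpha^j\in\Z$, a speed $\lambda_\alpha^j$ and a direction
$\omega_\alpha^j\in\R^n$. In a shock with states $u^\pm$, these last are
the shock speed and $(u^+-u^-)/|\sigma|$. In a rarefaction or a contact,
they are the values of $\lambda_k$ and $({\rm sgn}\,\sigma)\,r_k$ at the
corresponding point of the wave curve. At step $j$, a particle
{\it advances} by one node if $\theta_j<\lambda_\alpha^{j-1}$, and stays
otherwise. By \eqref{E:glimm},
\begin{equation}\label{E:step}
u^j=u^{j-1}-\int\omega_\alpha^{j-1}\,
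\one_{\{\theta_j<\lambda_\alpha^{j-1}\}}\,
\one_{I_{x_\alpha^{j-1}}}\,d\alpha \ .
\end{equation}

At a given node, the particles that have just arrived form a Riemann fan
with strengths $\sigma'_k$. Those that have stayed form an adjacent fan,
on its right, with strengths $\sigma''_k$. Two particles {\it collide} if
they belong to approaching waves, one in each fan. The colliding pairs have
measure $D$, as in \eqref{E:inter}. For each $k$, line up the
$k$--particles of the first fan and then those of the second. If
$\sigma'_k\sigma''_k<0$, remove the measure
$\min\{|\sigma'_k|,|\sigma''_k|\}$ from each of the two adjacent ends. The
remaining particles form, in the same order, the outgoing $k$--wave. To
match its strength, we remove or create a set of measure at most $CD$ at
the right end. If the signs disagree, both strengths are $O(D)$, and all
particles are replaced.

The {\it activity} of a set of steps is the measure of the particles
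created or removed in these steps, plus the sum over them of
\[
\int\bigl(|\lambda_\alpha^j-\lambda_\alpha^{j-1}|
+|\omega_\alpha^j-\omega_\alpha^{j-1}|\bigr)\,d\alpha \ ,
\]
the integral being taken over the particles present at both times.

\begin{lemma}\label{L:trace}
\begin{itemize}
\item[(a)] Two particles collide at most once.
\item[(b)] If $\alpha$ survives step $j$ and collides there with a set of
measure $a_\alpha$, then
$|\lambda_\alpha^j-\lambda_\alpha^{j-1}|
+|\omega_\alpha^j-\omega_\alpha^{j-1}|\le C(a_\alpha+D)$,
where $D$ refers to the node $x_\alpha^j$.
\item[(c)] The set of all particles that ever exist has measure at most
$2V_0$. The activity of the whole run is at most $CV_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For particles of different families the difference of the nodes is
monotone in time, and a collision changes it from $\pm1$ to $0$. If two
particles of the same family collide and both survive, they have the same
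sign. They then lie in the same shock, and stay together as long as both
exist.

(b) Let $\alpha$ be a $k$--particle of the first fan. By \eqref{E:inter},
the left state of its wave changes by $O(\sum_{h<k}|\sigma''_h|+D)$, and
its distance from the left end of the wave is unchanged. In a rarefaction
or a contact, these two data determine speed and direction. In a shock,
speed and direction are determined by the left state and the strength. The
strength changes by $\sigma''_k+O(D)$, and in this case the $k$--wave of
the second fan also approaches $\alpha$. For a particle of the second fan,
use the right state and the distance from the right end, which changes by
$O(D)$.

(c) Let $M_j$ be the measure of the particles that exist at some time
$\le j$. By (a), the sum of all $D$ up to step $j$ is at most $M_{j-1}^2$.
Hence $M_j\le V_0+CM_{j-1}^2$, and $M_j\le2V_0$ by induction. This bounds
the created and the removed particles. The rest of the activity is bounded
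by (b), because $\int a_\alpha\,d\alpha\le2D$ at each node.
\end{proof}

We pass to step~(2). Consider one sweep \eqref{E:sweep} in the run. Number
its steps $1,\dots,m$, and denote by $u$ and $u^m$ the functions at its
beginning and at its end. We regard $u$ as fixed, so that expectations
refer to the phase $\Theta$ alone. For the particles of $u$ we omit the
superscript $0$. Define
\begin{align}
B_\alpha&={\rm meas}\Bigl\{\beta\colon\ |x_\beta-x_\alpha|\le m \ ,\quad
|\lambda_\beta-\lambda_\alpha|>\frac1{8m}\Bigr\} \ , \qquad
\N(u)=\int B_\alpha\,d\alpha \ ,\label{E:N}\\
U(t)&=u-\int\omega_\alpha\,
\one_{\left[\ve x_\alpha,\,\ve x_\alpha+t\lambda_\alpha\right[}\,d\alpha
\ .\label{E:U}
\end{align}
Thus $U$ is the sum of the Riemann fans of $u$, which cross each other
without interacting. Its variation is at most $CV_0$, so $U(t)\in\D$.

\begin{lemma}\label{L:free}
$\bigl\|S_{m\ve}u-U(m\ve)\bigr\|\le C\,m\ve\,\N(u)$.
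\end{lemma}

\begin{proof}
Split each rarefaction into jumps of strength at most $\nu<1/(4m)$, each
moving with the speed of one of its particles. This gives piecewise
constant functions $U_\nu$, with $U_\nu(0)=u$ and $U_\nu(t)\to U(t)$. Their
jumps cross at finitely many times.

Take any other time $t\in\left]0,m\ve\right[$. Consider a jump of
$U_\nu(t)$, of family $k$, size $J$ and speed $\lambda$. Its left state is
$u^-+e$, where $u^-$ is its left state in the original fan and $e$ is a
signed sum of the jumps that it has crossed. The wave strengths in the
Riemann problem $(v,v+J)$ are $C^2$ functions of $(v,J)$ that vanish for
$J=0$. They therefore change by $O(|J||e|)$ when $v$ passes from $u^-$ to
$u^-+e$. So the solution of the displaced problem consists of a $k$--wave
with speeds $\lambda+O(|e|+\nu)$ and of other waves of total strength
$O(|J||e|)$. At time $h$, its $L^1$ distance from the traveling jump is at
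most $Ch|J|(|e|+\nu)$. (This is the estimate of~\cite{BC} for Riemann
problems, with the fluxes $f$ and $f(\cdot-e)$.)

Two jumps that cross before time $m\ve$ start from distinct nodes. These
are at most $m$ apart, and the two speeds differ by at least $1/m$. The
pairs formed by their particles are thus counted in \eqref{E:N}, whence
$\sum|J||e|\le C\N(u)$. By (iii) and Lemma~\ref{L:err},
$\|S_{m\ve}u-U_\nu(m\ve)\|\le Cm\ve(\N(u)+\nu)$. Let $\nu\to0$.
\end{proof}

The next lemma is the central point. The speed of a particle changes during
the sweep, in a way that depends on $\Theta$, and could in principle be
driven across the nearest sampling point. We bound this change, up to the
step at which it matters, by a quantity that does {\it not} depend on
$\Theta$.

\begin{lemma}\label{L:key}
There is a constant $C_1$ with this property. Let $\alpha$ be a particle of
$u$ with $C_1B_\alpha\le1/(8m)$, and let $\theta_{j_*}$ be a point of the
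sweep nearest to $\lambda_\alpha$. If $j<j_*$ and $\alpha$ is present at
time $j$, then $|\lambda_\alpha^j-\lambda_\alpha|\le C_1B_\alpha$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the set of pairs (time $j$, node $i$) with $0\le j\le m$
and $x_\alpha-m+j\le i\le x_\alpha+m$. It contains the path of $\alpha$,
and no particle enters it from outside. Call {\it white} the particles
$\beta$ of $u$ with $|x_\beta-x_\alpha|\le m$ and
$|\lambda_\beta-\lambda_\alpha|\le1/(8m)$. Call {\it black} all other
particles in $\Gamma$, including those created there. At time $0$ the black
particles have measure $B_\alpha$. We prove, by induction on $j<j_*$, that
\begin{equation}\label{E:white}
|\lambda_\beta^j-\lambda_\beta|\le C_1B_\alpha
\quad\text{for every white $\beta$ that lies in $\Gamma$ at time $j$.}
\end{equation}

Assume \eqref{E:white} at the times before $j$. At those times, the white
speeds in $\Gamma$ are within $1/(4m)$ of $\lambda_\alpha$. On the other
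hand, $\theta_1,\dots,\theta_j$ are at distance at least $1/(2m)$ from
$\lambda_\alpha$. Hence, in each of the first $j$ steps, the white
particles either all advance or all stay, and no two of them collide.

Let $b$ be the measure of the black particles that have existed up to time
$j$, and let $D_\Gamma$ be the sum of the $D$ in $\Gamma$ up to that time.
Every collision involves a black particle. By Lemma~\ref{L:trace}(a),(c),
\[
D_\Gamma\le2V_0\,b \ , \qquad b\le B_\alpha+CD_\Gamma \ .
\]
Since $V_0$ is small, $b\le2B_\alpha$. A white particle collides only with
black ones, and at most once with each. By Lemma~\ref{L:trace}(b), its
speed has changed by at most $C(b+D_\Gamma)\le C_1B_\alpha$, for a suitable
$C_1$ depending only on $f$.
\end{proof}

\begin{lemma}\label{L:local}
If $\A$ is the activity of the sweep, then
\[
\E\,\bigl\|u^m-P_\Theta S_{m\ve}u\bigr\|
\le C\,m\ve\,\bigl(\N(u)+\E\,\A\bigr) \ .
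\]
\end{lemma}

\begin{proof}
Let $\pi(\lambda)$ be the number of points of the sweep that are smaller
than $\lambda$. By \eqref{E:sweep}, it is also the number of integers
$r\ge0$ with $r+\Theta<m\lambda$. Hence \eqref{E:U} gives
\begin{equation}\label{E:PU}
P_\Theta U(m\ve)=u-\int\omega_\alpha\,
\one_{\left[\ve x_\alpha,\,\ve x_\alpha+\ve\pi(\lambda_\alpha)\right[}\,
d\alpha \ .
\end{equation}
Compare this with the sum of \eqref{E:step} over $j=1,\dots,m$. A particle
that is created or removed contributes at most $Cm\ve$ to the $L^1$ norm of
either expression. A particle that survives the whole sweep passes over
consecutive cells, starting from $x_\alpha$. Call $\pi_\alpha$ their number
in the actual scheme. Then
\begin{equation}\label{E:duh}
\bigl\|u^m-P_\Theta U(m\ve)\bigr\|\le Cm\ve\,\A
+C\ve\int_{\text{survivors}}|\pi_\alpha-\pi(\lambda_\alpha)|\,d\alpha \ .
\end{equation}

The last integrand is at most the number of steps $j$ for which $\theta_j$
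separates $\lambda_\alpha^{j-1}$ from $\lambda_\alpha$. At such a step
\[
|\theta_j-\lambda_\alpha|\le\Delta_\alpha
:=\max_{0\le i\le m}|\lambda_\alpha^i-\lambda_\alpha| \ .
\]
The points $\theta_j$ have spacing $1/m$, and those with $j\ne j_*$ are at
distance at least $1/(2m)$ from $\lambda_\alpha$. So there are at most
$4m\Delta_\alpha$ such steps other than $j_*$. Moreover,
$\int\Delta_\alpha\,d\alpha\le\A$.

By Lemma~\ref{L:key}, the step $j_*$ can be counted only if
$C_1B_\alpha>1/(8m)$ or $|\theta_{j_*}-\lambda_\alpha|\le C_1B_\alpha$.
Since $B_\alpha$ and $\lambda_\alpha$ do not depend on $\Theta$, this event
has probability at most $8C_1mB_\alpha$. Taking expectations in
\eqref{E:duh}, we obtain
\[
\E\,\bigl\|u^m-P_\Theta U(m\ve)\bigr\|
\le Cm\ve\,\bigl(\N(u)+\E\,\A\bigr) \ .
\]
Finally, by \eqref{E:iso} and Lemma~\ref{L:free},
$\E\,\|P_\Theta U(m\ve)-P_\Theta S_{m\ve}u\|\le Cm\ve\,\N(u)$.
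\end{proof}

It remains to carry out step~(3). Consider $K$ consecutive sweeps of the
same length $m$, with independent uniform phases
$\Theta_1,\dots,\Theta_K$. Let $u_0$ be the function at the beginning,
$u_p$ the one after the $p$--th sweep, and $\A_p$ the activity of that
sweep. The following estimate is of the type introduced by Bony~\cite{Bo}
for kinetic equations.

\begin{lemma}\label{L:pairs}
$\displaystyle\sum_{p=1}^K\E\,\N(u_{p-1})\le C\,m^2$.
\end{lemma}

\begin{proof}
Let $\phi(z)=\max\{-1,\min\{1,z/(2m)\}\}$. For two particles present at
time $j$, set $z_j=x_\alpha^j-x_\beta^j$ and
$\zeta_j=\lambda_\alpha^j-\lambda_\beta^j$. The increment $z_{j+1}-z_j$
equals ${\rm sgn}\,\zeta_j$ if $\theta_{j+1}$ separates the two speeds, and
vanishes otherwise. Hence, if both survive the step,
\[
Y_j(\alpha,\beta):=\zeta_j\bigl(\phi(z_{j+1})-\phi(z_j)\bigr)\ge0 \ .
\]
Summing by parts over the common lifetime of the pair,
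\[
\sum_jY_j(\alpha,\beta)\le2+\sum_j|\zeta_j-\zeta_{j-1}| \ .
\]
Let $\mathcal Y_p$ be the sum of $\iint Y_j\,d\alpha\,d\beta$ over the
steps of the $p$--th sweep. By Lemma~\ref{L:trace}(c),
$\sum_p\mathcal Y_p\le C$ and $\sum_p\A_p\le C$.

Now condition on $\Theta_1,\dots,\Theta_{p-1}$, and take a pair counted in
$\N(u_{p-1})$. The interval between its two initial speeds is longer than
$1/(8m)$. With probability at least $1/16$, the middle half of this
interval contains a point of the sweep.

Call a particle of $u_{p-1}$ {\it spoiled} if, during the sweep, it is
removed or its speed moves by more than $1/(32m)$ from the initial value.
The spoiled particles have measure at most $32m\A_p$. Suppose that the
event above occurs and that neither particle of the pair is spoiled. Then,
at the step where that sampling point is used, it separates the two
current speeds. Moreover $|\zeta_j|\ge1/(16m)$ and
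$|z_j|,|z_{j+1}|\le2m$. Thus $Y_j\ge1/(32m^2)$. Integrating over the pairs,
\[
\frac1{16}\,\N(u_{p-1})\le
\E\bigl[\,32m^2\,\mathcal Y_p+Cm\,\A_p\bigm|
\Theta_1,\dots,\Theta_{p-1}\bigr] \ .
\]
Take expectations and sum over $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
For $K$ sweeps as above, set $T_p=P_{\Theta_p}S_{m\ve}$. Then
\[
u_K-T_K\cdots T_1u_0=\sum_{p=1}^K\Bigl(T_K\cdots T_{p+1}u_p
-T_K\cdots T_{p+1}T_pu_{p-1}\Bigr) \ .
\]
Both $u_p$ and $T_pu_{p-1}$ are independent of
$\Theta_{p+1},\dots,\Theta_K$. So \eqref{E:lip} applies to each term, and
gives a random analogue of Lemma~\ref{L:err}. By Lemmas~\ref{L:local},
\ref{L:pairs} and~\ref{L:trace}(c),
\[
\E\,\bigl\|u_K-T_K\cdots T_1u_0\bigr\|
\le C\sum_{p=1}^K\E\,\bigl\|u_p-T_pu_{p-1}\bigr\|\le C\,\ve\,m^3 \ .
\]
Together with \eqref{E:kuz}, this yields
\begin{equation}\label{E:epoch}
\E\,\bigl\|u_K-S_{Km\ve}u_0\bigr\|\le C\,\ve\,\bigl(\sqrt K+m^3\bigr) \ .
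\end{equation}
An incomplete sweep at the end adds at most $Cm\ve$, because in one step
both the scheme and the semigroup move by at most $C\ve$.

Apply \eqref{E:epoch} to the steps $2^{7\ell}<j\le\min\{N,2^{7(\ell+1)}\}$,
conditionally on the earlier phases. Here $m=2^\ell$ and
$K\le2^{6\ell+7}$, so the expected error is at most $C\ve2^{3\ell}$. The
initial projection and the first step contribute $C\ve$. By (ii), all these
errors add up to
\[
\E\,\bigl\|u^N-S_{N\ve}\bar u\bigr\|
\le C\ve+C\ve\sum_{2^{7\ell}<N}2^{3\ell}\le C\,\ve\,N^{3/7} \ ,
\]
which is \eqref{E:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:as}]
Let $\ve=2^{-p}$. By \eqref{E:main}, (ii) and Markov's inequality, the
error exceeds $p^2\ve^{4/7}$ with probability $O(p^{-2})$. The
Borel--Cantelli lemma concludes the proof.
\end{proof}

\section{Glimm's Scheme with Independent Samples}\label{S:iid}

We now prove Theorem~\ref{T:iid}. With independent samplings, the scheme
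is exactly the evolution of Proposition~\ref{P:ideal} with $\tau=\ve$.
Since $\|u^0-\bar u\|\le\ve\,\TV(\bar u)$, from \eqref{E:kuz} and (ii) we
get
\[
\E\,\bigl\|u^N-S_{N\ve}\bar u\bigr\|\le C\ve\sqrt N+C\ve
\le C\sqrt{\ve\,t} \ .
\]

For optimality, let $\bar u$ coincide on $[-2,2]$ with a single shock or
contact discontinuity at the origin, of size $J$ and speed $\lambda$. Let
$t=N\ve\le1$. The other waves do not reach this jump before time $1$. At
each step the numerical jump advances with probability $\lambda$,
independently of the past. It is therefore located at $\ve Z$, where $Z$
is binomial with parameters $N$ and $\lambda$. Hence
\[
\E\,\bigl\|u^N-S_t\bar u\bigr\|\ge|J|\,\ve\;\E\,|Z-N\lambda|
\ge c\,\sqrt{\ve\,t} \ ,
\]
where $c>0$ depends on $J$ and $\lambda$. The proof is complete.

\begin{remark}
The constant in \eqref{E:kuz} does not depend on $\tau$. Thus, as in the
scalar case~\cite{Lu}, the error depends only on the number of samplings.
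A sweep imitates the saving that comes from rare sampling, while solving
nothing more than Riemann problems.
\end{remark}

\section{Lower Bounds for Arbitrary Sequences}\label{S:lower}

This section contains the proof of Theorem~\ref{T:lower}. We construct many
data that the scheme cannot tell apart, as in Bakhvalov's lower bounds for
quadrature~\cite{Ba}. Consider the system
\begin{equation}\label{E:ex}
\left\{ \begin{array}{c}
a_t+\frac14\,a_x=0\\[3pt]
b_t+\left[\left(\frac12+a\right)b\right]_x=0 \ .
\end{array} \right.
\end{equation}
Its speeds are $1/4$ and $1/2+a$, and both fields are linearly degenerate.
Set $z=(1/4+a)\,b$. The Riemann problem with states $(a^-,z^-)$ and
$(a^+,z^+)$ has the middle state $(a^+,z^-)$, and its second wave has speed
$1/2+a^+$.

Fix a small $\eta>0$, and let $g=\lfloor q/8\rfloor$ and $h=\eta/(64q)$.
For $a_0\in[0,\eta]$ and $\xi\in\{0,1\}^g$ take the data
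\[
\bar b=\eta\,\one_{\left[-2,0\right[} \ , \qquad
\bar a=a_0\,\one_{\left[0,2\right[}+h\sum_{l=1}^g\xi_l\,\one_{G_l} \ ,
\qquad G_l=\Bigl[\frac{l-1}{q},\frac lq\Bigr[ \ .
\]
They are constant on cells, and their total variation is $O(\eta)$.

In the exact and in the numerical solution, $z$ equals $\eta/4$ on an
interval and vanishes elsewhere. Where $z\ne0$ we have $b\ge\eta/2$. At
time $1$ the left end of this interval is negative. Call $X$ the exact
position of its right end at time $1$, and $X^\ve$ the numerical one. Then
\begin{equation}\label{E:front}
\bigl\|u^N-S_1\bar u\bigr\|\ge\frac\eta2\,|X^\ve-X| \ .
\end{equation}

Relative to the profile of $a$, the exact front has speed $1/4+a$. It
crosses all the intervals $G_l$ before time $1/2$. Therefore
\begin{equation}\label{E:X}
X=\frac14+\Bigl(\frac14+a_0\Bigr)\Bigl(1+\vartheta\sum_l\xi_l\Bigr) \ ,
\end{equation}
where
\[
\vartheta=\frac1q\Bigl(\frac1{1/4+a_0}-\frac1{1/4+a_0+h}\Bigr)
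\ge\frac hq=\frac{\eta\,\ve}{64} \ .
\]
In the scheme, the profile of $a$ advances by one cell at step $j$ exactly
when $\theta_j<1/4$. The front advances exactly when $\theta_j<1/2+a$,
where $a$ is the value in the cell on its right.

Fix the sequence $(\theta_j)$. Call a step $j\le N$ {\it critical} if
\[
\frac12+a_0\le\theta_j<\frac12+a_0+h \ .
\]
For $a_0$ uniform in $[0,\eta]$, the mean number of critical steps is at
most $Nh/\eta=q/64$. Hence, with probability at least $1/2$, there are at
most $q/32$ of them. Fix such an $a_0$.

Say that the index $l$ is {\it seen} if, at some critical step, the cell on
the right of the front lies in the current translate of $G_l$. At the other
steps, the values $a_0$ and $a_0+h$ lead to the same move. By induction on
$j$, changing $\xi_l$ for unseen indices $l$ alters neither the path of the
numerical front nor the set of seen indices. Thus $\{0,1\}^g$ is
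partitioned into subcubes on which $X^\ve$ is constant, each of dimension
\[
d\ge g-\frac q{32}\ge\frac q{16} \ .
\]

By \eqref{E:X}, on such a subcube $X$ has oscillation at least
$\vartheta d/4$. So one of its vertices satisfies
$|X^\ve-X|\ge c\,\ve q=c\,\ve^{1/2}$, and \eqref{E:front} gives~(a).

If instead $\xi$ is uniform on the subcube, then $X-X^\ve$ is a constant
plus $(1/4+a_0)\vartheta$ times a binomial variable with parameters $d$ and
$1/2$. The mean of $|X^\ve-X|$ is then at least
$c\,\ve\sqrt q=c\,\ve^{3/4}$. Consequently, for every fixed sequence, the
error averaged over $a_0\in[0,\eta]$ and $\xi\in\{0,1\}^g$ is at least
$c\,\ve^{3/4}$. Integrate with respect to the law of the sequence. By
Fubini's theorem, some pair $(a_0,\xi)$ satisfies~(b).

\begin{remark}
The datum in~(a) depends on the sequence and on $\ve$, so there is no
conflict with Corollary~\ref{C:as}. Theorems~\ref{T:main}
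and~\ref{T:lower} place the best exponent for randomized sampling, in the
class of systems considered here, between $4/7$ and $3/4$. We do not
determine it, and we do not claim that $4/7$ is optimal. The assumption
that each field is genuinely nonlinear or linearly degenerate enters both
through the functional $\Phi$ and through Lemma~\ref{L:trace}; systems
outside this class are not covered.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AM} F.~Ancona and A.~Marson, \emph{Sharp convergence rate of the
Glimm scheme for general nonlinear hyperbolic systems}, Comm. Math. Phys.
\textbf{302} (2011), 581--630.

\bibitem{Ba} N.~S.~Bakhvalov, \emph{On the approximate calculation of
multiple integrals} (in Russian), Vestnik Moskov. Univ. (1959), no.~4,
3--18.

\bibitem{BC} S.~Bianchini and R.~M.~Colombo, \emph{On the stability of the
standard Riemann semigroup}, Proc. Amer. Math. Soc. \textbf{130} (2002),
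1961--1973.

\bibitem{BiM} S.~Bianchini and S.~Modena, \emph{Quadratic interaction
functional for general systems of conservation laws}, Comm. Math. Phys.
\textbf{338} (2015), 1075--1152.

\bibitem{Bo} J.-M.~Bony, \emph{Solutions globales born\'ees pour les
mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace},
Journ\'ees \'Equations aux d\'eriv\'ees partielles, 1987.

\bibitem{Br1} A.~Bressan, \emph{The unique limit of the Glimm scheme},
Arch. Rational Mech. Anal. \textbf{130} (1995), 205--230.

\bibitem{Br2} A.~Bressan, \emph{Hyperbolic Systems of Conservation Laws.
The One-Dimensional Cauchy Problem}, Oxford University Press, 2000.

\bibitem{Br3} A.~Bressan, \emph{One dimensional hyperbolic conservation
laws: past and future}, arXiv:2310.16707.

\bibitem{BLY} A.~Bressan, T.-P.~Liu and T.~Yang, \emph{$L^1$ stability
estimates for $n\times n$ conservation laws}, Arch. Rational Mech. Anal.
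\textbf{149} (1999), 1--22.

\bibitem{BM} A.~Bressan and A.~Marson, \emph{Error bounds for a
deterministic version of the Glimm scheme}, Arch. Rational Mech. Anal.
\textbf{142} (1998), 155--176.

\bibitem{Ch} A.~J.~Chorin, \emph{Random choice solution of hyperbolic
systems}, J. Comput. Phys. \textbf{22} (1976), 517--533.

\bibitem{Co} P.~Colella, \emph{Glimm's method for gas dynamics}, SIAM J.
Sci. Statist. Comput. \textbf{3} (1982), 76--110.

\bibitem{CG} R.~M.~Colombo and G.~Guerra, \emph{On the stability functional
for conservation laws}, Nonlinear Anal. \textbf{69} (2008), 1581--1598.

\bibitem{G} J.~Glimm, \emph{Solutions in the large for nonlinear hyperbolic
systems of equations}, Comm. Pure Appl. Math. \textbf{18} (1965), 697--715.

\bibitem{HS} D.~Hoff and J.~Smoller, \emph{Error bounds for Glimm
difference approximations for scalar conservation laws}, Trans. Amer. Math.
Soc. \textbf{289} (1985), 611--642.

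\bibitem{HJY} J.~Hua, Z.~Jiang and T.~Yang, \emph{A new Glimm functional
and convergence rate of Glimm scheme for general systems of hyperbolic
conservation laws}, Arch. Rational Mech. Anal. \textbf{196} (2010),
433--454.

\bibitem{K} N.~N.~Kuznetsov, \emph{Accuracy of some approximate methods for
computing the weak solutions of a first-order quasi-linear equation}, USSR
Comput. Math. Math. Phys. \textbf{16} (1976), 105--119.

\bibitem{L} T.-P.~Liu, \emph{The deterministic version of the Glimm
scheme}, Comm. Math. Phys. \textbf{57} (1977), 135--148.

\bibitem{LY} T.-P.~Liu and T.~Yang, \emph{Well-posedness theory for
hyperbolic conservation laws}, Comm. Pure Appl. Math. \textbf{52} (1999),
1553--1586.

\bibitem{Lu} B.~J.~Lucier, \emph{Error bounds for the methods of Glimm,
Godunov and LeVeque}, SIAM J. Numer. Anal. \textbf{22} (1985), 1074--1081.

\bibitem{MB} S.~Modena and S.~Bianchini, \emph{Convergence rate of the
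Glimm scheme}, Bull. Inst. Math. Acad. Sin. (N.S.) \textbf{11} (2016),
235--300.

\end{thebibliography}

\end{document}
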